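# The exact convergence exponent of isotonic least squares in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the interior rate of convergence of the multivariate isotonic least squares estimator at a smooth, strictly increasing regression function. For random design in dimension $d\ge3$, the error in every $L^p$ norm, $1\le p\le\infty$, is $n^{-\gamma_d+o(1)}$, where $\gamma_3=2/9$, $\gamma_4=5/24$, and $\gamma_d=1/d$ for $d\ge5$. The exponent previously known for this estimator was $1/(2d)$. The new exponent also exceeds the value $1/(d+2)$ attained by block estimators.

## 1. Introduction

Let $(X_i,Y_i)$, $i\le n$, be i.i.d., where $X_i$ has a positive $C^2$ density $\pi$ on $[0,1]^d$. Let $f\in C^2([0,1]^d)$ satisfy $\partial_jf>0$ for all $j$. We consider two models.

* **(A)** $Y_i=f(X_i)+\omega_i$, where $\omega_i$ is independent of $X_i$, centred and nondegenerate, and $\mathbb Ee^{c|\omega_i|}<\infty$ for some $c>0$.
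* **(B)** $0<f<1$ and $Y_i=1\{U_i\le f(X_i)\}$, where $U_i$ is uniform on $[0,1]$ and independent of $X_i$.

The least squares estimator (LSE) $\hat f$ is any coordinatewise nondecreasing function minimising $\sum_i(Y_i-\hat f(X_i))^2$. An event holds *with overwhelming probability* (w.o.p.) if its failure probability decays faster than every power of the large parameter.

**Theorem 1.** *Let $d\ge3$ and*
$$\gamma_d=\min\Big\{\frac{d+1}{6d},\ \frac1d\Big\}.$$
*For every closed cube $K\subset(0,1)^d$ and every $\varepsilon>0$, w.o.p.*
$$n^{-\gamma_d-\varepsilon}\le\int_K|\hat f-f|\,dx\le\sup_K|\hat f-f|\le n^{-\gamma_d+\varepsilon}.$$

The factor $n^{o(1)}$, boundary behaviour, lattice designs and the case $d=2$ are not treated.

### Previous results

Han, Wang, Chatterjee and Samworth [9] bounded the $L^2$ error of the LSE by $n^{-1/(2d)}$ up to logarithms; see also Han [8]. This is minimax over all bounded monotone functions. Faster rates were known for piecewise constant functions and for functions of fewer variables. To my knowledge, no better exponent was known for strictly increasing $f$, even for linear $f$.

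The difficulty of analysing the LSE motivated the block estimators of Fokianos, Leucht and Neumann [6] and Deng and Zhang [5]. Han and Zhang [10] showed that the max–min block estimator has exact pointwise rate $n^{-1/(d+2)}$ at such $f$.

| Exponent | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|
| LSE, previous $L^2$ bound | $1/6$ | $1/8$ | $1/(2d)$ |
| Block estimator, pointwise | $1/5$ | $1/6$ | $1/(d+2)$ |
| **LSE, Theorem 1** | $\mathbf{2/9}$ | $\mathbf{5/24}$ | $\mathbf{1/d}$ |

There is no conflict with the local minimax bound of [10], whose alternatives need not be bounded in $C^2$. Bagchi and Dhar [1] state a pointwise limit law for the LSE; I have not compared their hypotheses with ours. Under ours, Theorem 1 excludes a nondegenerate limit with normalisation $n^{1/(d+2)}$.

### Method

Parts of our proof resemble the method of Mösching and Dümbgen [12] for one covariate. They read the isotonic fit threshold by threshold, localise it by a min–max formula, and apply concentration simultaneously over polynomially many windows.

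For $d\ge3$, the noise maximised over lower sets has a mean much larger than its fluctuations. We therefore apply concentration to the *min–max value itself*, with a window bounded by two surfaces. We then identify its mean as an elastic energy. Thus the noise smooths the level sets of the LSE.

Heuristically, in units of the spacing between design points, a bump of height $A$ and width $r$ costs $A^2r^{d-3}$ and gains noise of size $(Ar^{d-1})^{1/2}$. These balance at $A=r^{(5-d)/3}$. The signal limits the width to $r=n^{1/(2d)}$, which suggests $\gamma_d$.

This roughness exponent was predicted for random-field interfaces by Grinstein and Ma [7] and by Villain. Dembin, Elboim and Peled [4] proved it for a model with a built-in Dirichlet energy; see [3] for a planar isoperimetric model. Our problem has no such term, so the elastic energy must be derived. We also borrow the scaling symmetry of longest-chain problems [2], surface swapping in the spirit of [14], and the blow-up method of [15]. The one substantial external result used is Savin's theorem [13], stated in Section 4.

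## 2. Surfaces in a Poisson environment

Put
$$m=d-1,\qquad \zeta_*=\max\{(4-m)/3,\,0\},\qquad\text{so that}\quad \gamma_d=\frac{2-\zeta_*}{2d}.$$

Let $W=\sum w_i\delta_{x_i}$, where the $x_i$ form a unit-rate Poisson process in $\mathbb R^d$. The marks $w_i$ are i.i.d. and centred, with $\mathbb Ee^{|w|/C}\le C$ and $\mathbb E|w|\ge1/C$. All estimates are uniform over such mark laws. In arguments involving sequences, the law may vary along the sequence.

**Lemma 2.** *Suppose $F$ depends on the points in a region of volume at most $v$, where $v\ge1$, and adding a point with mark $w$ changes $F$ by at most $|w|$. Then $\log\mathbb Ee^{\lambda(F-\mathbb EF)}\le Cv\lambda^2$ for $|\lambda|\le c$.*

*Proof.* Reveal $\lceil v\rceil$ cells of volume at most one in turn. The martingale difference of a cell is bounded by $|W|(\text{cell})+\mathbb E|W|(\text{cell})$, which has a uniformly bounded exponential moment. ∎

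Write $x=y+s\mathbf 1$, with $y$ in the hyperplane $\sum y_i=0$. Identify this hyperplane isometrically with $\mathbb R^m$, and let $Q_T=[0,T]^m$.

A *surface* is a function $h:\mathbb R^m\to\mathbb R$ such that $\{s<h(y)\}$ is a lower set of $\mathbb R^d$. Equivalently,
$$h(y)-h(y')\le N(y'-y),\qquad N(v)=\max_{i\le d}v_i\in[\,|v|/d,\ |v|\,].$$
So surfaces are 1-Lipschitz, and $1/d$-Lipschitz functions are surfaces. Being a surface is a local property, preserved by maxima and minima. A function satisfying the inequality on a subset extends to a surface by the formula $\inf_z(h(z)+N(z-y))$.

The *energy* of $h$ over $\Omega$ is
$$\mathcal W_\Omega(h)=\int_{\Omega\times\mathbb R}(1_{s<h(y)}-1_{s<0})\,dW .$$
The total energy of a finite family depends only on its multiset of values at each $y$. In particular, sorting surfaces pointwise gives surfaces with the same total energy.

The *$a$-tube* about a function $\phi$ consists of the surfaces with $|h-\phi|\le a$. Define
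$$M(\phi,a;\Omega)=\mathbb E\max_{|h-\phi|\le a}\mathcal W_\Omega(h),$$
with value $-\infty$ for an empty tube. We choose maximisers as functions of the points in the tube over $\Omega$. If $\phi$ is a surface, truncation shows that the constraint need only be imposed over $\Omega$.

Deterministic functions have expected energy zero. Hence adding a constant to $\phi$ does not change $M$, and every random surface in a deterministic $a$-tube satisfies
$$|\mathbb E\mathcal W_\Omega(h)|\le Ca|\Omega|. \tag{1}$$

The function $M$ is subadditive in $\Omega$. By (1), it changes by at most $Ca|\Omega\triangle\Omega'|$ when $\Omega$ is replaced by $\Omega'$. So for periodic or affine $\phi$ the limit
$$e(\phi,a)=\lim_{T\to\infty}T^{-m}M(\phi,a;Q_T)$$
exists, and dilates of any parallelepiped give the same limit per unit volume. Put
$$\tau(a)=e(0,a),\qquad \tau=\sup_a\tau(a).$$
Then
$$T^m\tau(a)\le M(0,a;Q_T)\le (T+Ca)^m\tau(a). \tag{2}$$
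The first inequality is subadditivity. For the second, take maximisers over cubes separated by gaps of width $Ca$, and extend them to one surface in the tube. The gaps contribute mean zero. In particular $\tau\ge cM(0,1;Q_1)\ge c'>0$.

For $q$ in the hyperplane with $|q|<1/d$, put $\sigma(q)=\prod_{i\le d}(1-dq_i)^{1/d}$. The map $x_i\mapsto(1-dq_i)x_i/\sigma(q)$ preserves order and volume, and the new height is $(s-q\cdot y)/\sigma(q)$. It therefore multiplies base area by $\sigma(q)$, and
$$e(q\cdot y,a)=\sigma(q)\,\tau(a/\sigma(q)). \tag{3}$$
Here $\sigma\le1$, its Hessian on the hyperplane is negative definite, and $\sigma(q)=1-\frac d2|q|^2+O(|q|^3)$.

**Lemma 3.** *For bounded continuous functions and $a,b>0$, with $\Omega$ suppressed:*

1. $M(\phi,a)+M(\psi,a)\le M(\phi\vee\psi,a)+M(\phi\wedge\psi,a)$.
2. $M(\phi\vee\psi,a)+M(\phi\wedge\psi,a)\le M(\phi,3a)+M(\psi,3a)$.
3. $\frac1k\sum_{i\le k}M(\phi_i,a)\le M(\bar\phi,a+b)$, *where* $\bar\phi=\frac1k\sum_i\phi_i$.

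*Proof.* For part 1, sort the two maximisers.

For part 2, let $h^+$ and $h^-$ be maximisers in the $a$-tubes about $(\phi\vee\psi)-2a$ and $(\phi\wedge\psi)+2a$. Then $h^+<h^-$ near $\{\phi=\psi\}$. Set
$$(h_1,h_2)=\begin{cases}(h^+\vee h^-,\ h^+\wedge h^-)&\text{on }\{\phi>\psi\},\\ (h^-,\ h^+)&\text{elsewhere.}\end{cases}$$
The two definitions agree near the interface. So $h_1,h_2$ are surfaces within $3a$ of $\phi,\psi$, with the same total energy as $h^+,h^-$.

For part 3, sort maximisers for the centres $\phi_i+jb$, where $i\le k$ and $1\le j\le J$. Count the centres below a given height. This shows that the $l$-th smallest centre lies between $\bar\phi+lb/k$ and $\bar\phi+lb/k+b$, except for a number of indices bounded independently of $J$. Use (1) for the exceptions, divide by $kJ$, and let $J\to\infty$. ∎

The next lemma converts regularity of maximisers into convergence of $\tau(a)$.

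**Lemma 4.** *Let $A$ be large, $S\ge A$ an integer, $T=S^3$, and $1\le\rho\le S$. Let $Q'$ be $Q_T$ enlarged by $2S$ on every side, and let $h$ be a maximiser for $M(0,A;Q')$. Let $\delta$ be the probability that $h$ oscillates by more than $A/20$ on some cube of side $\rho$ in $Q_T$. Then*
$$\tau(A)-\tau(A/2)\le C\big(\sqrt{A\rho^{-m}}+A^2/S+A\sqrt\delta\big).$$

*Proof.* Let $\phi$ be a deterministic surface with $|\phi|\le A$. The average $\bar\phi$ of its translates by $\{1,\dots,S^2\}^m$ oscillates by at most $C$ on cubes of side $S$. Each translation changes $M(\phi,A/5;Q_T)$ by at most $CAS^2T^{m-1}$. Apply Lemma 3(3) with $b=1$, divide $Q_T$ into cubes of side $S$, and use (2) and $\tau(A/2)\le CA$. This gives
$$M(\phi,A/5;Q_T)\le T^m\big(\tau(A/2)+CA^2/S\big). \tag{4}$$

Classify the surfaces satisfying the oscillation bound by their values on a grid of mesh $\rho$, rounded to multiples of $A/20$. There are at most $\exp(C(T/\rho)^m)$ classes. Over $Q_T$, each class lies within $A/5$ of a representative $\phi$. By Lemma 2, the expected maximum energy over all these tubes exceeds the right side of (4) by at most $C\sqrt{AT^m(T/\rho)^m}$.

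The exceptional event contributes at most $CAT^m\sqrt\delta$, by Cauchy–Schwarz. Finally, (1) and (2) give $\mathbb E\mathcal W_{Q_T}(h)\ge T^m\tau(A)-CAST^{m-1}$. ∎

Surfaces are Lipschitz, so we may take $\rho=cA$, $\delta=0$ and $S\to\infty$. Since $m\ge2$, summing over dyadic scales gives
$$c\le\tau\le C,\qquad \tau-\tau(A)\le CA^{-(m-1)/2}. \tag{5}$$

## 3. The limiting energy

Consider widths $r_k$ and heights $A_k\to\infty$ such that
$$\theta_k:=A_k/r_k\to\theta\in[0,\infty),\qquad \tau-\tau(\eta A_k)=o(\theta_k^2)\quad\text{for every }\eta>0. \tag{6}$$
For continuous $\mathbb Z^m$-periodic $\phi$, put $\phi^k(y)=A_k\phi(y/r_k)$ and
$$D(\phi)=\sup_{\eta>0}\ \lim_k\frac{\tau-e(\phi^k,\eta A_k)}{\tau\theta_k^2}\in[0,\infty].$$
The limit is taken along an arbitrary fixed free ultrafilter.

On $P=\{p:\theta|p|<1/(2d)\}$ define
$$L(p)=\begin{cases}\frac d2|p|^2,&\theta=0,\\ \theta^{-2}(1-\sigma(\theta p)),&\theta>0.\end{cases}$$
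Write $I(\phi)=\int_{Q_1}L(\nabla\phi)$ and $\mathcal L\phi=\operatorname{tr}(\nabla^2L(\nabla\phi)\nabla^2\phi)$.

**Proposition 5.** *If $\phi$ is smooth and periodic with $\nabla\phi\in P$ everywhere, then $D(\phi)=I(\phi)$. Moreover, for every continuous periodic $v$,*
$$D(v)\ge D(\phi)-\int_{Q_1}(v-\phi)\,\mathcal L\phi. \tag{7}$$

*Proof.* By construction, $D$ is invariant under translations and addition of constants, and is lower semicontinuous under uniform convergence. By (6), $D(0)=0$. By Lemma 3, $D$ is convex and
$$D(\phi\vee\psi)+D(\phi\wedge\psi)=D(\phi)+D(\psi).$$
Thus sorting a finite family preserves the sum of its $D$-values.

**Step 1: comparison of gradient distributions.** Call a periodic function *rational* if it is continuous and piecewise affine with rational coefficients. Let $\mu_\phi$ be the distribution of its gradient on $Q_1$. We claim that, for finite families of rational functions and positive weights,
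$$\sum\alpha_i\mu_{\phi_i}\le\sum\beta_j\mu_{\psi_j}\quad\Longrightarrow\quad\sum\alpha_iD(\phi_i)\le\sum\beta_jD(\psi_j). \tag{8}$$

By perturbing and scaling the weights, we may assume that they are integers and that the hypothesis is strict at each atom of its left side. Choose a rational $b>0$ such that all coefficients of all affine pieces lie in $b\mathbb Z$. Associate with $\phi$ the family
$$\phi(\cdot-z/l)+jb/l,\qquad z\in\{1,\dots,l\}^m,\quad j\in\mathbb Z,\quad |jb/l|\le J .$$

At a generic $y$, members with gradient $p$ take values in $p\cdot y+(b/l)\mathbb Z$. For an atom $p$ of $\mu_\phi$, each such value has multiplicity $l^m(\mu_\phi\{p\}+O(1/l))$ in the range $|s|\le J-\|\phi\|_\infty$. Outside that range the multiplicity is no larger.

Fix $l$ large. Take $\alpha_i$ copies of the family of $\phi_i$ with cutoff $J$, and $\beta_j$ copies of the family of $\psi_j$ with cutoff $J+C$. At generic $y$, the first multiset of values is contained in the second. By continuity this holds at every $y$.

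The remaining values, when sorted, are continuous periodic functions. Indeed, they are the roots of the quotient of two monic polynomials with continuous coefficients. Since $D\ge0$ and sorting preserves sums, the first family has $D$-sum at most that of the second. Divide by $J$ and let $J\to\infty$ to get (8).

**Step 2: zigzags.** Let $p\in P\setminus\{0\}$ and $\lambda\in(0,1]$ be rational, and choose a rational $b>0$ with $p\in b\mathbb Z^m$. Let $Z_{p,\lambda}(y)=z(p\cdot y)$, where $z$ is the $b$-periodic zigzag with slopes $1$ and $-\lambda$ and minimum $z(0)=0$. Then
$$(1+\lambda^{-1})\mu_{Z_{p,\lambda}}=\delta_p+\lambda^{-1}\delta_{-\lambda p}.$$
We claim that
$$(1+\lambda^{-1})D(Z_{p,\lambda})\le L(p)+\lambda^{-1}L(-\lambda p), \tag{9}$$
$$2D(Z_{p,1})\ge L(p)+L(-p). \tag{10}$$

Both proofs rearrange an infinite stack of tube maximisers, described in rescaled coordinates. To compare average energies, fix the base $Q_T$, truncate the stack at height $J$, and let $J\to\infty$ and then $T\to\infty$. For fixed $T$, the truncation affects a bounded number of surfaces, whose contribution is bounded by (1).

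For (9), use the planes $p\cdot y+jb$ and $-\lambda p\cdot y+i\lambda b$, with $i,j\in\mathbb Z$. The two families have densities in the ratio $1:\lambda^{-1}$. They cross at heights $(i+j)b\lambda/(1+\lambda)$, and sorting them gives translates of $Z_{p,\lambda}$. Sort their tube maximisers and apply (3) and (6).

For (10), put $u=2p\cdot y/b$ and measure heights in units of $b/2$. For $l\in\mathbb Z$, let $h_l$ be a maximiser in the $\eta$-tube about
$$(1-4\eta)l+\operatorname{dist}(u-l,2\mathbb Z),\qquad \eta<1/6 .$$
If $j-l$ is an odd integer, then $h_l>h_{l+1}$ near $u=j$, and $h_l<h_{l+1}$ near $u=j+\frac12$. Define a rising and a falling piece by
$$\begin{cases}(h_l\vee h_{l+1},\ h_l\wedge h_{l+1}),&j\le u\le j+\frac12,\\ (h_{l+1},\ h_l),&j+\frac12\le u\le j+1.\end{cases}$$
The rising pieces join into surfaces within $C\eta$ of planes of gradient $(1-4\eta)p$. The falling pieces do the same with the opposite gradient. The multiset of values is unchanged. Hence (3) gives
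$$2D(Z_{p,1})\ge L((1-4\eta)p)+L(-(1-4\eta)p).$$
Let $\eta\to0$ to obtain (10).

**Step 3: identification.** Let $\phi$ be rational with gradients in $P$, and put $Z_{0,\lambda}=0$. By (8) and (9),
$$D(\phi)\le I(\phi)+\lambda^{-1}I(-\lambda\phi).$$
Letting $\lambda\to0$ gives $D(\phi)\le I(\phi)$. By (8) and (10),
$$D(\phi)+D(-\phi)\ge I(\phi)+I(-\phi).$$
Hence $D(\phi)=I(\phi)$.

The closure of the rational functions in $W^{1,\infty}$ is a Banach space containing the smooth periodic functions. On its open subset $\{\theta\|\nabla\phi\|_\infty<1/(2d)\}$, lower semicontinuity gives $D\le I$. A locally bounded convex function is continuous, so $D=I$ there.

For smooth $v$, inequality (7) follows from convexity by differentiating at $\phi$ along the segment to $v$. For continuous $v$, mollify. By convexity, translation invariance and lower semicontinuity, mollification does not increase $D$. ∎

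Since the ultrafilter was arbitrary, for $\phi$ as in the proposition and each $\eta>0$,
$$\tau-e(\phi^k,\eta A_k)\le C_\phi\theta_k^2\quad\text{for all large }k. \tag{11}$$

## 4. Regularity and confinement

Call $\zeta\in(\zeta_*,1)$ *admissible* if $\tau-\tau(a)\le Ca^{2-2/\zeta}$ for $a\ge1$. By (5), $4/(m+3)$ is admissible.

Fix an admissible $\zeta$, a number $0<\varepsilon<1-\zeta$, and an arbitrary large constant $C_0$. Let $\xi$ be a large parameter and put $\Lambda=(\log\xi)^{C_0}$.

### The min–max event

A *frame* consists of integer parameters $(y_0,s_0,r,A)$, bounded by $\xi^{C_0}$, with $r,A\ge1$. It rescales a surface to $\tilde h(y)=(h(y_0+ry)-s_0)/A$.

A *template* consists of a rational ball $B$, two polynomials $\phi_0,\psi_0$ with rational coefficients, and a rational $\eta>0$. For a frame and a template, define
$$V=\max_{|\tilde h-\psi_0|\le2\eta\text{ on }B}\ \ \min_{|\tilde g-\phi_0|\le2\eta\text{ on }B}W\{y\in y_0+rB,\ g(y)\le s<h(y)\}, \tag{12}$$
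whenever both classes of surfaces are nonempty.

Enumerate the templates. Among the first $\lfloor\xi\rfloor$, keep those whose tubes over $B$ lie within distance $\log\xi$ of the origin. Let $\mathcal G_\xi$ be the event that, for these templates and all frames,
$$|V-\mathbb EV|\le\xi^\varepsilon\sqrt{Ar^m}.$$
By Lemma 2 and a union bound, $\mathcal G_\xi$ holds w.o.p.

If $A\ge c\xi^\varepsilon r^\zeta$, then admissibility and $\zeta>(4-m)/3$ give
$$\tau-\tau(\eta A)=o(A^2/r^2),\qquad \xi^\varepsilon\sqrt{Ar^m}+\Lambda=o(A^2r^{m-2}). \tag{13}$$

### Limits of local maximisers

Let $G=G^+-G^-$ be a difference of locally finite positive measures. Call a surface $h$ a *local maximiser for $W+G$ on $\Omega$ with barrier $b$* if:

* $|h|\le b$ on $\Omega$;
* no surface obeying this bound, and agreeing with $h$ outside a compact subset of $\Omega$, has $(W+G)$-energy larger by more than $1$.

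Consider $\xi_k\to\infty$, realisations $W_k$ in $\mathcal G_{\xi_k}$, and local maximisers $h_k$ for $W_k+G_k$. Take frames with $A_k\ge c\xi_k^\varepsilon r_k^\zeta$ and $A_k/r_k\to\theta<\infty$. Suppose the rescaled domains exhaust $\mathbb R^m$ and $\tilde h_k\to u$ locally uniformly. Let $\tilde G_k^\pm$ be the images of $G_k^\pm$ in rescaled coordinates, divided by $\tau A_k^2r_k^{m-2}$.

**Lemma 6.** *In this setting, let a smooth $\varphi$ touch $u$ from above at $y_1$, with $\theta|\nabla\varphi(y_1)|<1/(20d)$. Suppose the rescaled lower barriers stay a positive distance below $u(y_1)$. Suppose also that, for some $\kappa\ge0$ and all boxes $S$ in a neighbourhood of $(y_1,u(y_1))$,*
$$\tilde G_k^+(S)\to0,\qquad \liminf_k\tilde G_k^-(S)\ge\kappa|S|.$$
*Then $\mathcal L\varphi(y_1)\ge\kappa$.*

*Symmetrically, for touching from below, with the upper barrier and with $G^+,G^-$ exchanged, $\mathcal L\varphi(y_1)\le-\kappa$.*

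*Proof.* Suppose $\mathcal L\varphi(y_1)<\kappa$. Add a small multiple of $|y-y_1|^2$ to $\varphi$, and then subtract a small constant. This gives a function $\phi$ and a small rational ball $B\ni y_1$ such that
$$\phi>u\text{ on }\partial B,\qquad \mathcal L\phi<\kappa\text{ on }\bar B,\qquad \Delta:=\int_B(u-\phi)_+>0.$$
Using a cutoff, extend $\phi$ from $\bar B$ to a smooth periodic function with gradient in $P$.

For small $\eta$, choose a template with $\phi_0,\psi_0$ within $\eta$ of $\phi,u$ on $B$. For large $k$, the surface $h_k$ is allowed in the maximum in (12). Every $g$ allowed in the minimum lies above $h_k$ near the boundary of the ball. So replacing $h_k$ by $h_k\wedge g$ over the ball is a permitted modification. Local maximality gives, over that ball,
$$(W_k+G_k)\{g\le s<h_k\}\ge-1 .$$
The assumptions on $G_k$, the event $\mathcal G_{\xi_k}$ and (13) now imply
$$\mathbb EV\ge\tau A_k^2r_k^{m-2}\big(\kappa\Delta-C\eta-o(1)\big). \tag{14}$$

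Take a fresh Poisson environment and a maximiser $g$ for $M(\phi^k,\eta A_k;Q_T)$. Over each periodic copy of $r_kB$, choose a surface $h_j$ attaining the maximum in the corresponding copy of (12), and replace $g$ by $g\vee h_j$. Each replacement gains at least that copy of $V$.

The resulting surface lies in the $3\eta A_k$-tube about $v^k$, where $v$ is periodic and equals $\phi\vee u$ on $B$ and $\phi$ off the copies of $B$. Therefore
$$e(v^k,3\eta A_k)\ge e(\phi^k,\eta A_k)+r_k^{-m}\,\mathbb EV .$$
Use (14), pass to the limit in $k$, and let $\eta\to0$. This gives $D(v)\le D(\phi)-\kappa\Delta$. But (7) gives $D(v)>D(\phi)-\kappa\Delta$, a contradiction.

For the symmetric statement, exchange maxima and minima throughout. The relevant variable is $\min_h\max_gW\{h\le s<g\}$, whose concentration we also include in $\mathcal G_\xi$. ∎

We use the following case of **Savin's theorem** [13]. Let $F(X,p)$ be smooth, nondecreasing in the symmetric matrix $X$, and uniformly elliptic near $(0,0)$, with $F(0,0)=0$. Then there are $c,C>0$ such that every viscosity solution of $F(\nabla^2u,\nabla u)=0$ in $B_1$ with $\|u\|_\infty\le c$ satisfies $\|u\|_{C^2(B_{1/2})}\le C$.

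**Lemma 7.** *On $\mathcal G_\xi$, for large $\xi$, the following holds. Let $H\ge\xi^\varepsilon\rho^\zeta$ and $|y_c|+\rho+H\le\xi^{C_0-1}$. Let $h$ be a local maximiser on $B(y_c,2\rho)$, with any barrier, and suppose $|h|\le H$ there. Assume*
$$(G^++G^-)(S)\le C_1(H\rho^{-2}|S|+\Lambda)$$
*for all boxes $S\subset B(y_c,2\rho)\times[-2H,2H]$ with integer corners. Then*
$$|h(y)-h(y')|\le CH(|y-y'|/\rho)^\zeta\qquad\text{for }y,y'\in B(y_c,\rho).$$

*Proof.* Let $\delta(y)$ be the distance from $y$ to $\partial B(y_c,2\rho)$, and put
$$\mathcal N=\sup_{y\ne y'\in B(y_c,2\rho)}\frac{|h(y)-h(y')|}{H}\Big(\frac{\delta(y)}{|y-y'|}\Big)^\zeta<\infty .$$
If the lemma fails, there are examples with $\xi\to\infty$ and $\mathcal N\to\infty$. Choose a pair attaining at least $\mathcal N/2$, and set $r=|y-y'|$ and $A=|h(y)-h(y')|$. Then
$$A\le\min(r,2H),\qquad \delta(y)/r\to\infty,\qquad A\ge c\mathcal NH(r/\rho)^\zeta\ge\xi^\varepsilon r^\zeta .$$
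In particular $r,A\to\infty$.

Use the frame obtained by rounding $(y,h(y),r,A)$. By the definition of $\mathcal N$, the rescaled surfaces are uniformly $\zeta$-Hölder on balls exhausting $\mathbb R^m$. Along a subsequence, $A/r\to\theta\le1$ and the surfaces converge to a nonconstant, globally $\zeta$-Hölder function $u$. Near the graph of $u$, the rescaled measures have local mass at most
$$CHr^2/(\rho^2A)+o(1)\le C(r/\rho)^{2-\zeta}/\mathcal N+o(1)\to0.$$

By Lemma 6 with $\kappa=0$, $u$ solves $\mathcal Lu=0$ in the viscosity sense for test functions with $\theta|\nabla\varphi|<1/(20d)$. The barriers cause no exception. At a contact point with the limiting lower barrier, $u$ has a minimum, so any test function from above has nonnegative Hessian there. The upper barrier is symmetric.

If $\theta=0$, then $u$ is harmonic with sublinear growth, hence constant.

If $\theta>0$, apply Savin's theorem to $F(X,p)=\chi(p)\operatorname{tr}(\nabla^2L(p)X)$, where $\chi\ge0$ is a cutoff with small support that equals one near $0$. The functions $u(R\,\cdot)/R$ solve this equation and tend uniformly to zero on $B_1$ as $R\to\infty$. They are therefore bounded in $C^2(B_{1/2})$, and by interpolation their gradients tend to zero there. Again $u$ is constant.

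Both cases give a contradiction. ∎

**Proposition 8.** *Every $\zeta\in(\zeta_*,1)$ is admissible.*

*Proof.* Let $\zeta$ be admissible. In Lemma 4, take $S$ to be a sufficiently large power of $A$, rounded up. Apply Lemma 7 to the maximiser there, with $G=0$, $\xi=H=A$ and radius $\rho_0=A^{(1-\varepsilon)/\zeta}$. The oscillation condition of Lemma 4 then holds w.o.p. for $\rho=c\rho_0$. Hence
$$\tau(A)-\tau(A/2)\le CA^{(1-m(1-\varepsilon)/\zeta)/2}.$$
Sum over dyadic scales. Since $\varepsilon$ is arbitrarily small, every exponent in $(4\zeta/(3\zeta+m),1)$ is admissible.

The infimum $\zeta_0$ of the admissible exponents thus satisfies $\zeta_0\le4\zeta_0/(3\zeta_0+m)$. So $\zeta_0=0$ or $\zeta_0\le(4-m)/3$. In either case $\zeta_0=\zeta_*$. ∎

Put $R=\xi\log^5\xi$ and $s_\pm=\max(\pm s,0)$. Call $G$ *$\xi$-confining* if every box $S\subset\{|y|\le R,\ |s|\le R\}$ with integer corners satisfies
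$$\frac1{C_0\xi^2}\int_S(s_\mp-\Lambda)-\Lambda\ \le\ G^\pm(S)\ \le\ \frac{C_0}{\xi^2}\int_S(s_\mp+\Lambda)+\Lambda. \tag{15}$$

**Proposition 9.** *For every $\varepsilon'>0$, w.o.p. the following holds. If $G$ is $\xi$-confining and $h$ is a local maximiser on $B(0,R)$ with barrier at most $\xi\log^2\xi$, then*
$$|h|\le\xi^{\zeta_*+\varepsilon'}\quad\text{on }B(0,\xi\log^3\xi).$$

*Proof.* Choose $\zeta>\zeta_*$ and $\varepsilon>0$ with $\zeta+\varepsilon<\min(1,\zeta_*+\varepsilon')$. Put $\ell=\xi\log^3\xi$. It suffices to show that on $\mathcal G_\xi$, for large $\xi$,
$$\max_{|y|\le R}|h(y)|\exp(-|y|/\ell)\le\xi^{\zeta+\varepsilon}.$$

Suppose this fails along a sequence, and let $y_0$ attain the maximum. The barrier forces $|y_0|\le2\ell\log\xi=o(R)$. Assume $A=h(y_0)>0$; the other sign is symmetric.

Put $r=\max(\xi,A)$. Then $r=o(\ell)$ and $A\ge\xi^\varepsilon r^\zeta$. Moreover $|h|\le(1+o(1))A$ within any fixed multiple of $r$ from $y_0$.

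Rescale by the rounded frame $(y_0,0,r,A)$. The rescaled surfaces are locally equicontinuous. For $r=A$ this is the Lipschitz property, and for $r=\xi$ it is Lemma 7 with $\rho=\xi$ and $H=2A$. A subsequential limit satisfies $u\le1=u(0)$.

For boxes near the point $(0,1)$, (15) gives
$$\tilde G^+(S)\le C\Lambda r^2/(\xi^2A)+o(1)\to0,\qquad \liminf\tilde G^-(S)\ge c|S|.$$
Lemma 6 with $\varphi\equiv1$ now gives $0\ge c$, a contradiction. ∎

## 5. Matching lower bounds for $d=3,4$

In this section $m\in\{2,3\}$, so $\zeta_*=(4-m)/3>0$.

**Lemma 10.** *For $0<\zeta<\zeta_*$, we have $\tau-\tau(a)\ge a^{2-2/\zeta}$ for all large $a$.*

*Proof.* Suppose this fails along $a_k\to\infty$. Choose $\zeta<\zeta'<\zeta_*$, and put $A_k=a_k\log a_k$ and $r_k=A_k^{1/\zeta'}$. Then (6) holds with $\theta=0$.

Let $\phi$ be smooth and periodic, equal to $-1$ near $\partial Q_1$ and to $1$ on a ball $B\subset Q_1$. Over a large cube, take maximisers $h_0,h_1$ in the $A_k/4$-tubes about $0$ and $\phi^k$. Let $b_j$ be the $W$-mass of $\{h_0\le s<h_1\}$ over the $j$-th period cell.

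Since $h_0>h_1$ near cell boundaries, we may modify cells separately. Replacing $h_0$ by $h_0\vee h_1$ wherever $b_j>0$ gains $\sum(b_j)_+$. Replacing $h_1$ by $h_0\wedge h_1$ wherever $b_j<0$ gains $\sum(b_j)_-$. Neither new surface has limiting expected energy density above $\tau$. By (11), the average of $\mathbb E|b_j|$ is therefore asymptotically at most $CA_k^2r_k^{m-2}$.

On the other hand, $b_j$ is the $W$-mass of a copy of $r_kB\times(A_k/3,2A_k/3)$ plus an independent variable, because this set meets neither tube. A centred variable $Z$ satisfies $\mathbb E|Z+t|\ge\frac12\mathbb E|Z|$ for all $t$. Comparing second and fourth moments then gives $\mathbb E|b_j|\ge c\sqrt{A_kr_k^m}$.

Thus $A_k^3\ge cr_k^{4-m}$, contradicting $\zeta'<\zeta_*$. ∎

**Proposition 11.** *For every $\varepsilon'>0$, w.o.p. the following holds. If $G$ is $\xi$-confining and $h$ is a local maximiser on $B(0,R)$ with barrier $\xi\log^2\xi$, then*
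$$\int_\Omega h^2\ge\xi^{m+2\zeta_*-\varepsilon'},\qquad \Omega=B(0,2d\xi).$$

*Proof.* For small $\varepsilon$, put
$$A=\xi^{\zeta_*+\varepsilon},\qquad \xi_1=\xi^{1-12\varepsilon},\qquad a=\xi_1^{\zeta_*}\xi^\varepsilon,\qquad \Gamma=\tau-\tau(a).$$
Then $a=o(A)$, and Lemma 10 gives
$$\Gamma\ge\xi_1^{2\zeta_*-2}\xi^{-5\varepsilon}\ge\xi^{\varepsilon}A^2/\xi^2. \tag{16}$$

**Step 1: every surface of height at most $a$ can be improved.** Let $J=2m+1$. Choose a smooth periodic $\phi$ with $|\phi|\le1$, equal to $1$ near $\partial Q_1$ and to $-1$ on the inner cube $[1/(4J),1-1/(4J)]^m$. Define
$$V=\max_{|h'|\le a\text{ on }Q_\xi}\ \ \min_{|g-A\phi(\cdot/\xi)|\le A/4}W\{y\in Q_\xi,\ g\le s<h'\}.$$

As in Lemma 6, start with a maximiser $g$ in the tube about $A\phi(\cdot/\xi)$. In each period cell, replace it by $g\vee h_j'$, where $h_j'$ attains the maximum in that cell's copy of $V$. Proposition 8 shows that (6) holds for the scales $(\xi,A)$. By (11), the new surface has expected energy density at least
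$$\tau-CA^2/\xi^2+\xi^{-m}\mathbb EV .$$
Its absolute height is at most $a$ on all inner cubes.

Perform this construction, in the same environment, for the $J$ translates of the pattern by $(j\xi/J)(1,\dots,1)$, $0\le j<J$. Each coordinate of a point excludes it from the inner cubes of at most one translate. So every point lies in an inner cube for a majority of the translates.

The median of the $J$ surfaces therefore lies in the $a$-tube about $0$. Sorting gives
$$J\big(\tau-CA^2/\xi^2+\xi^{-m}\mathbb EV\big)\le(J-1)\tau+\tau(a).$$
By (16) and Lemma 2, w.o.p.
$$V\le-c\Gamma\xi^m. \tag{17}$$

**Step 2: comparison with stronger confinement.** By Proposition 9, $|h|\le A$ on $\Omega$. Let $\Phi$ denote $(W+G)$-energy over $\Omega$. Consider surfaces that agree with $h$ outside $\Omega$ and are bounded by $A$ in $\Omega$. Among them, choose $\bar h$ within $1$ of the supremum of
$$\Phi(\bar h)-\frac1{2\xi_1^2}\int_\Omega\bar h^2 .$$

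Then $\bar h$ is a local maximiser for the drift $G-\xi_1^{-2}s\,dy\,ds$. This drift is $\xi_1$-confining, with a larger $C_0$, about every integer point within bounded distance of $Q_\xi$. Proposition 9 and a union bound give $|\bar h|\le a$ on $Q_\xi$.

By (17), there is a $g$ such that replacing $\bar h$ by $\bar h\wedge g$ over $Q_\xi$ gains at least $c\Gamma\xi^m$ in $W$-energy. By (15), the loss in $G$-energy is at most $CA^2\xi^{m-2}$, which is negligible by (16). The optimality of $h$ and of $\bar h$ yields
$$\Phi(h)+1\ge\Phi(\bar h)+c'\Gamma\xi^m,\qquad \Phi(\bar h)+1\ge\Phi(h)-\frac1{2\xi_1^2}\int_\Omega h^2 .$$
Hence $\int_\Omega h^2\ge c\xi_1^2\Gamma\xi^m\ge\xi^{m+2\zeta_*-C\varepsilon}$. ∎

## 6. Proof of Theorem 1

Put $\xi=n^{1/(2d)}$. We may take the sample size to be Poisson with mean $n$. Conditioning it to equal $n$ multiplies failure probabilities by only $O(\sqrt n)$.

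### Level sets

For every lower set $E$, the projection inequalities give $\sum_{X_i\in E}(\hat f(X_i)-Y_i)\le0$. Equality holds when $E$ is a sublevel set of $\hat f$. Adding $\sum_{X_i\in E}(t-\hat f(X_i))$ gives the classical fact that
$$\{\hat f<t\}\ \text{ maximises }\sum_{X_i\in E}(t-Y_i)\ \text{ over lower sets }E. \tag{18}$$

### A preliminary bound

We first show that, on any fixed compact subset of $(0,1)^d$, w.o.p.
$$|\hat f-f|\le C\xi^{-1}\log n. \tag{19}$$

Divide $[0,1]^d$ into cells of side $1/\lceil\xi\rceil$. W.o.p. each cell contains at least $c\xi^d$ points and satisfies
$$\sup_{U\text{ upper set}}\Big|\sum_{X_i\in U\cap\text{cell}}(Y_i-f(X_i))\Big|\le C\xi^{d-1}. \tag{20}$$

To verify (20), freeze $\pi$ and $f$ at the centre of the cell. Under the natural coupling, this changes the marked process by total mass $O(\xi^{d-1})$ w.o.p. Now rescale to unit intensity. Represent the best lower set in the cell by a surface that depends only on the points in the cell. Points outside contribute mean zero, so its expected mass is at most $M(0,C\xi;Q_{C\xi})\le C\xi^{d-1}$, by (2) and (5). Lemma 2 gives the same bound w.o.p., since $d/2<d-1$. Complements and a change of sign give (20).

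Suppose $\hat f(x)\ge t=f(x)+C_2\xi^{-1}\log n$, and put $U=\{\hat f\ge t\}$. Let $\iota$ be the multi-index of the cell containing $x$. Let $E_j$ be the union of the cells with multi-index at most $\iota+j\mathbf 1$, and let $N_j$ count the cells of $E_j$ that meet $U$.

Since $1\le N_j\le n$, there is $j\le\log_2n+1$ with $N_{j+1}\le2N_j$. The diagonal successor of a cell meeting $U$ lies inside $U$. So $U\cap E_{j+1}$ contains at least $N_j$ full cells. For large $C_2$ we have $f\le t-\xi^{-1}\log n$ on $E_{j+1}$. Then (18) and (20) give
$$0\le\sum_{X_i\in U\cap E_{j+1}}(Y_i-t)\le N_j\xi^{d-1}(2C-c\log n)<0,$$
a contradiction. The other sign is symmetric. This proves (19).

### Reduction to the surface model

Fix $x^0$ in a compact subset of $(0,1)^d$, and put $t=f(x^0)$. Use the order-preserving coordinates
$$z_j=\xi^2c_j\int_0^{x_j-x^0_j}\exp(b_jv)\,dv .$$
Here $b_j=\partial_j\log\pi(x^0)$, and the $c_j>0$ are proportional to $\partial_jf(x^0)$, with $\prod_jc_j=\pi(x^0)$.

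Write $z=y+s\mathbf 1$. On the window $|y|,|s|\le2R$, Taylor expansion gives
$$\text{design intensity}=1+O(\xi^{-2}\log^{10}\xi),\qquad f-t=\xi^{-2}\big(\kappa_0s+O(\log^{10}\xi)\big), \tag{21}$$
where $c\le\kappa_0\le C$.

Couple the design in the window with a unit-rate process by thinning. Give that process the marks $-\omega_i$ in model (A), or $t-1\{U_i\le t\}$ in model (B), and call it $W$. Write
$$\sum_i(t-Y_i)\delta_{z(X_i)}=W+G .$$

A point common to both processes contributes to $G$ a bounded weight, with the sign of $t-f$ and with conditional mean $t-f$. The unmatched points have intensity $O(\xi^{-2}\log^{10}\xi)$ and subexponential weights. Chernoff bounds and a union bound over boxes show that $G$ is $\xi$-confining w.o.p.

Let $\{s\ge h(y)\}$ be the upper set generated by the design points with $\hat f(X_i)\ge t$. W.o.p. every cube of side $\log\xi$ in the window contains a design point. By (19) and (21), it follows that $|h|\le C\xi\log\xi$ on $B(0,R)$. By (18), $h$ is a local maximiser there with barrier $\xi\log^2\xi$. Monotonicity also gives, for $|y|,|s|\le R$,
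$$\hat f<t\ \text{ if }s<h(y)-C\log\xi,\qquad \hat f\ge t\ \text{ if }s>h(y)+C\log\xi. \tag{22}$$
All probability bounds are uniform in $x^0$.

### The upper bound

Proposition 9 and (22) give, w.o.p.,
$$\hat f(x^0-\delta\mathbf 1)<f(x^0)\le\hat f(x^0+\delta\mathbf 1),\qquad \delta=C\xi^{\zeta_*-2+\varepsilon}.$$
Take a union bound over a grid of mesh $1/n$ in a neighbourhood of $K$. Since $\hat f$ is monotone and $f$ is Lipschitz, $\sup_K|\hat f-f|\le C\delta$. As $\xi^{\zeta_*-2}=n^{-\gamma_d}$, the upper bound follows.

### The lower bound for $d=3,4$

By (21) and (22), $|\hat f-f|\ge c\xi^{-2}|s|$ between heights $0$ and $h(y)$, apart from layers of polylogarithmic thickness. Integrate this and use Propositions 9 and 11. W.o.p.,
$$\int_{\mathcal B(x^0)}|\hat f-f|\,dx\ge c\,n^{-1}\xi^{m+2\zeta_*-2-\varepsilon},$$
where
$$\mathcal B(x^0)=\{x:|x-x^0|\le C/\xi,\ |f(x)-f(x^0)|\le C\xi^{\zeta_*-2+\varepsilon}\}.$$

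Choose a maximal disjoint family of these deterministic sets, with centres in a smaller cube inside $K$. The sets obtained by doubling both bounds cover that cube, and each has volume at most $C\xi^{-m+\zeta_*-2+\varepsilon}$. So the family has at least $c\xi^{m+2-\zeta_*-\varepsilon}$ members. Since $n=\xi^{2m+2}$, a union bound and summation give
$$\int_K|\hat f-f|\ge c\xi^{\zeta_*-2-2\varepsilon}.$$

### The lower bound for $d\ge5$

Divide $K$ into cells of side comparable to $n^{-1/d}$. Call a cell *good* if it contains exactly one design point $X_i$, this point lies in its middle third, and $|Y_i-f(X_i)|\ge c$. For small $c$, independence shows that a positive fraction of the cells are good w.o.p.

Consider a good cell. If $\hat f(X_i)=Y_i$, the error at $X_i$ is at least $c$. Otherwise some other design point comparable to $X_i$ has the same fitted value, since the fit at $X_i$ could be improved if none did. Along the segment to that point, $\hat f$ is constant and $f$ changes at a rate bounded below.

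In both cases the error is at least $cn^{-1/d}$ at a point whose distance from the cell boundary is at least $cn^{-1/d}$. Since $\hat f$ is monotone and $f$ is Lipschitz, half of this error persists on a subcube of side $c'n^{-1/d}$. Summing over good cells gives $\int_K|\hat f-f|\ge cn^{-1/d}$.

This completes the proof of Theorem 1. ∎

## 7. Conditional distributions and quantiles

Let $F_x$ be the conditional distribution function of a real response. Let $\hat F_x(v)$ be the antitonic least squares fit to the indicators $1\{Y_i\le v\}$, extended monotonically in $x$ and $v$. Rates for this estimator with one covariate are given in [12], and consistency with several covariates in [11].

**Corollary 12.** *Let $d\ge3$, let the design be as above, and let $J$ be a compact interval. Suppose $F_x(v)$ is $C^2$ on $[0,1]^d\times J$, with $0<F<1$ and $\partial_{x_j}F<0$ for all $j$. Then for every $\varepsilon>0$, w.o.p.*
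$$n^{-\gamma_d-\varepsilon}\le\sup_{x\in K,\,v\in J}|\hat F_x(v)-F_x(v)|\le n^{-\gamma_d+\varepsilon}.$$
*If also $\partial_vF>0$, the same upper bound holds for $|\hat F_x^{-1}(\beta)-F_x^{-1}(\beta)|$. It is uniform over $x\in K$ and those $\beta$ for which $F_x^{-1}(\beta)$ lies in a fixed compact subset of the interior of $J$.*

*Proof.* Apply Theorem 1 in model (B) to $f(x)=1-F_x(v)$. Its proof is uniform in $v\in J$. Take a union bound over thresholds of mesh $1/n$, and use monotonicity in $v$. The quantile bound follows by inversion, since $\partial_vF$ is bounded below. ∎
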